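\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\prt}{par}
\DeclareMathOperator{\BP}{BP}
\DeclareMathOperator{\dimWL}{dim_{\mathsf{WL}}}

\title{The Weisfeiler-Leman Algorithm Detects Minimum Separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $2$-dimensional Weisfeiler-Leman algorithm is known to detect separators of size~$2$. We show that the same dimension suffices for minimum separators of unbounded size. The algorithm determines the vertex connectivity of every $n$-vertex graph whose connectivity is at most $n/2$, and it recognizes the vertices that lie in a minimum separator.

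Our method also proves Brouwer's conjecture from 1996: the vertex connectivity of every connected constituent graph of an association scheme equals its degree. For connected non-complete graphs of degree $d$ in which all vertices receive the same color, we obtain the optimal lower bound $\frac23(d+1)$.

Finally, a construction based on the plane of order $4$ raises the lower bound on the Weisfeiler-Leman dimension of graphs of treewidth $k$ from $k/2-O(1)$ to $3k/4-O(1)$.
\end{abstract}

\section{Introduction}

The $k$-dimensional Weisfeiler-Leman algorithm ($k$-WL) colors the $k$-tuples of vertices of a graph and refines the coloring until it becomes stable. Its classical version, $2$-WL, goes back to \cite{WL68}. The \emph{WL dimension} of a graph class is the least $k$ for which $k$-WL distinguishes each member of the class from all non-isomorphic graphs. It is infinite for the class of all graphs \cite{CFI92}, but finite for every class with an excluded minor \cite{Grohe17}.

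To determine this dimension for a given class, one usually cuts a graph along small separators and treats the pieces one at a time. This requires the algorithm to detect the separators. Kiefer, Ponomarenko, and Schweitzer \cite{KPS19} showed that $2$-WL detects cut vertices and that $3$-WL detects $2$-separators. Kiefer and Neuen \cite{KN22} lowered the second dimension to $2$ and deduced that $2$-WL has access to the decomposition into $3$-connected components. This is the starting point of the recent proof that planar graphs have WL dimension $2$ \cite{GMRV26}.

For larger separators, the known arguments need a higher dimension. In \cite{KN22}, separators of size $k$ are detected by $k$-WL. The connectivity as a number can be obtained from $3$-WL, by individualizing two terminals and averaging the linear program for minimum cuts over the classes of color refinement (cf.\ \cite{GKMS14}). To our knowledge, it was open whether $2$-WL recognizes even $4$-connectivity.

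\paragraph{Our Contribution}

We prove that $2$-WL determines the connectivity $\kappa(G)$ of every $n$-vertex graph $G$ with $\kappa(G)\le n/2$, and that it knows which vertices lie in a minimum separator (Theorem~\ref{thm:main}). In particular, for every $k$, it recognizes $k$-connectivity among graphs with at least $2k-2$ vertices. The dimension is optimal, since $1$-WL does not distinguish regular graphs of equal order and degree. The key is Theorem~\ref{thm:key}, which turns a minimum separator into one that is definable from a single vertex. It also gives a short proof of the theorem of Kiefer and Neuen on $2$-separators.

The result has a combinatorial counterpart. Brouwer \cite{Brouwer96} conjectured that the vertex connectivity of a connected constituent graph of an association scheme equals its degree. This was known for strongly regular graphs \cite{BM85}, for distance-regular graphs \cite{BK09}, and for schemes satisfying an additional closure condition \cite{EP06}. For general schemes, the best bound we are aware of is that such a graph is a cycle or $3$-connected \cite{KM17,KN22}. Godsil's weaker conjecture on edge connectivity \cite{Godsil81} was proved recently by Sun, Yang, and Xu \cite{SYX25}, who list Brouwer's conjecture as open. We prove it for all association schemes, without assuming symmetry or commutativity (Corollary~\ref{cor:brouwer}). More generally, the two connectivity theorems of Mader \cite{Mader70} and Watkins \cite{Watkins70} for edge- and vertex-transitive graphs remain true when orbits are replaced with the color classes of $2$-WL (Theorems~\ref{thm:edge} and~\ref{thm:vertex}).

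Our last result concerns the class $\mathcal T_k$ of graphs of treewidth at most $k$. Kiefer and Neuen proved $\lceil k/2\rceil-2\le\dimWL(\mathcal T_k)\le k$ for $k\ge2$ and asked for the gap to be narrowed. We show that $\dimWL(\mathcal T_k)\ge 3k/4-9$ for $k\ge25$ (Theorem~\ref{thm:tw}). This part is independent of the results on separators.

\paragraph{Further Related Work}

Several of our tools are standard. The intersection of minimum separations and the notion of an atom come from the work of Mader and Watkins. Threshold rounding is the usual way to solve the linear program for minimum cuts, and averaging linear programs over stable colorings is studied in \cite{GKMS14}. The projection of positive semidefinite matrices onto a matrix algebra is familiar from the symmetry reduction of semidefinite programs; see \cite{MRV24} for its connection to $2$-WL. The new step is to round both sides of a separation independently and to control the intersection by a single quadratic inequality. Our lower bound uses the parity gadgets and the twist-moving strategy of Cai, F\"urer, and Immerman \cite{CFI92}, together with a new gadget.

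\section{Preliminaries}

\subsection{Graphs}

All graphs are finite, simple, and undirected. A \emph{separation} of $G=(V,E)$ is a partition $(A,S,B)$ of $V$ into three possibly empty sets such that no edge joins $A$ to $B$. It is \emph{proper} if $A$ and $B$ are both non-empty, and then $S$ is a \emph{separator}. The \emph{connectivity} $\kappa(G)$ is the least size of a separator, with $\kappa(K_n)=n-1$. It is at most the minimum degree $\delta(G)$.

The \emph{meet} of two separations $(U,T,W)$ and $(U',T',W')$ is the separation
\[
(U\cap U',\;T^*,\;W\cup W'),\qquad T^*=(U\cap T')\cup(T\cap U')\cup(T\cap T').
\]
An \emph{atom} is a set $A$ of least size for which there is a proper separation $(A,S,B)$ with $|S|=\kappa(G)$.

\begin{lemma}[Mader \cite{Mader71}]\label{lem:mader}
Let $G$ be connected and not complete. If an atom intersects a separator of size $\kappa(G)$, then it has at most $\kappa(G)/2$ vertices.
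\end{lemma}

\subsection{The Weisfeiler-Leman Algorithm}

A coloring $\chi$ of $V^2$ is a \emph{coherent coloring} of $G$ if the following conditions hold.
\begin{itemize}
\item[(C1)] The color $\chi(x,y)$ determines $\chi(y,x)$, whether $x=y$, and whether $xy\in E$.
\item[(C2)] For all colors $c,c'$, the color $\chi(x,y)$ determines the number of vertices $z$ with $\chi(x,z)=c$ and $\chi(z,y)=c'$.
\end{itemize}
We call $\chi(x,x)$ the \emph{color of $x$} and write $F_x$ for the set of vertices with this color. The conditions imply that $\chi(x,y)$ determines the colors of $x$ and $y$. They also imply that the color of $x$ determines how often each color occurs among the pairs $(x,y)$, and among the pairs $(y,x)$.

The coloring $\chi_G$ computed by $2$-WL is the coarsest coherent coloring of $G$. We write $G\simeq_k H$ if $k$-WL does not distinguish $G$ and $H$. If $G\simeq_2H$, then $\chi_G$ and $\chi_H$ are \emph{jointly coherent}: they use the same colors, and (C1) and (C2) hold with $(x,y)$ ranging over $V(G)^2\cup V(H)^2$.

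A separation is \emph{$x$-definable} if the part that contains a vertex $y$ depends only on $\chi(x,y)$.

\begin{lemma}\label{lem:transfer}
Let $G$ and $H$ have jointly coherent colorings, where possibly $G=H$, and suppose that $x\in V(G)$ and $x'\in V(H)$ have the same color. Given an $x$-definable separation of $G$, partition $V(H)$ by the same rule with $x'$ in place of $x$. The result is a separation of $H$ whose parts have the same sizes.
\end{lemma}

\begin{proof}
The sizes agree because each color occurs equally often at $x$ and at $x'$. Let $y'z'$ be an edge of $H$. Choose $y$ such that $(x,y)$ has the color of $(x',y')$. By (C2), there is a neighbor $z$ of $y$ such that $(x,z)$ has the color of $(x',z')$. So an edge between the outer parts in $H$ would yield such an edge in $G$.
\end{proof}

\paragraph{Pebble Games}

A position of the \emph{bijective $k$-pebble game} $\BP_k(G,H)$ consists of at most $k$ pairs in $V(G)\times V(H)$, and the initial position is empty. In each round, Spoiler either removes a pair or, if fewer than $k$ are present, requests a new one. In the latter case, Duplicator chooses a bijection $V(G)\to V(H)$, and Spoiler adds a vertex together with its image. Duplicator wins if every position is a partial isomorphism. She has a winning strategy in $\BP_{k+1}(G,H)$ if and only if $G\simeq_kH$ \cite{CFI92,Hella96}.

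\paragraph{Association Schemes}

An \emph{association scheme} is a coherent coloring $\chi$ of a complete graph in which all vertices have the same color. Each off-diagonal color $c$ defines a \emph{constituent graph} with edge set $\{xy\mid\chi(x,y)=c\}$. Note that $\chi$ is a coherent coloring of each constituent graph.

\section{Averaging a Separation}\label{sec:average}

Throughout this section, $G=(V,E)$ is a non-complete graph with a coherent coloring $\chi$, and $\omega\colon V\to\mathbb R_{>0}$ is a weight function that is constant on each $F_x$. A \emph{minimum separation} is a proper separation whose separator has the least possible total weight. We fix a minimum separation $(A,S,B)$ and put $\kappa=\omega(S)$.

We first outline the strategy. If $G$ has enough automorphisms, one intersects $A$ with an image of $B$ to obtain a new minimum separation. A coherent coloring need not come with any automorphisms, so we replace the images of $A$ and $B$ with random separations defined by the colors. These have expected weight $\kappa$. This alone is not sufficient, because they may be improper and then lighter than $\kappa$. We show that the meet of two such separations has expected weight at least $\kappa$ nevertheless, and at most $\kappa$ on average. The resulting equality gives the theorem.

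For $X,Y\in\{A,S,B\}$, let $p_X(x)=|F_x\cap X|/|F_x|$ and
\[
P_{XY}(x,y)=\frac{|\{(x',y')\in X\times Y\mid\chi(x',y')=\chi(x,y)\}|}{|\{(x',y')\in V^2\mid\chi(x',y')=\chi(x,y)\}|}.
\]
Observe that $P_{XY}(x,y)=P_{YX}(y,x)$ and $P_{XX}(x,x)=p_X(x)$.

\begin{lemma}\label{lem:basic}
The following statements hold for all $x,y,z\in V$.
\begin{enumerate}
\item $\sum_YP_{XY}(x,y)=p_X(x)$ and $\sum_XP_{XY}(x,y)=p_Y(y)$.
\item $\sum_{v}\omega(v)P_{XY}(x,v)=p_X(x)\,\omega(Y)$ and $\sum_{v}\omega(v)P_{XY}(v,y)=\omega(X)\,p_Y(y)$.
\item If $yz\in E$ and $X\in\{A,B\}$, then $P_{XX}(x,y)\le P_{XX}(x,z)+P_{XS}(x,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries of a uniformly random pair of color $\chi(x,y)$ are uniformly distributed on $F_x$ and $F_y$, respectively. This gives Part~1.

The set $F_x\times V$ is a union of color classes $R$, and each of them contains exactly $|R|/|F_x|$ pairs $(x,v)$. The weight of the second entry is constant on $R$. Hence the first sum in Part~2 equals
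\[
\frac1{|F_x|}\sum_R\ \sum_{(x',v')\in R\cap(X\times Y)}\omega(v')=p_X(x)\,\omega(Y).
\]
The second sum is symmetric.

For Part~3, choose $(x',y',z')$ uniformly among the triples whose pairs have the same colors as the corresponding pairs of $(x,y,z)$. By (C2), both $(x',y')$ and $(x',z')$ are uniformly distributed on their color classes. Since $y'z'$ is an edge, $x',y'\in X$ implies $z'\in X\cup S$.
\end{proof}

The next inequality is the only algebraic ingredient of the proof.

\begin{lemma}\label{lem:psd}
$\displaystyle\sum_{x,y}\omega(x)\omega(y)P_{AS}(x,y)P_{SA}(x,y)\le\sum_{x,y}\omega(x)\omega(y)P_{AA}(x,y)P_{SS}(x,y)$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the space of real $2\times2$ block matrices whose blocks are $V\times V$ matrices that are constant on the color classes. By coherence, $\mathcal A$ contains the identity and is closed under multiplication. The orthogonal projection onto $\mathcal A$ with respect to the trace inner product averages the entries over each color class in each block. Let $a$ be the concatenation of the characteristic vectors of $A$ and $S$. Then the projection of $aa^{\mathsf T}$ is the symmetric matrix
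\[
Q=\begin{pmatrix}P_{AA}&P_{AS}\\P_{SA}&P_{SS}\end{pmatrix}.
\]
Let $N$ be the orthogonal projector onto the sum of the eigenspaces of $Q$ with negative eigenvalue. It is a polynomial in $Q$, so $N\in\mathcal A$. Therefore $\tr(NQ)=\tr(Naa^{\mathsf T})=a^{\mathsf T}Na\ge0$, which forces $N=0$. Thus $Q$ is positive semidefinite.

So is the matrix obtained from $Q$ by exchanging the two block rows and the two block columns. By the Schur product theorem, the entrywise product of these two matrices,
\[
\begin{pmatrix}P_{AA}\circ P_{SS}&P_{AS}\circ P_{SA}\\P_{AS}\circ P_{SA}&P_{AA}\circ P_{SS}\end{pmatrix},
\]
is positive semidefinite. Evaluating its quadratic form at $(\omega,-\omega)$ gives the claim.
\end{proof}

We now define the random separations. Let $x$ be a vertex with $p_A(x)>0$ and let $\theta\in(0,1)$. The \emph{$A$-level} at $x$ with threshold $\theta$ is the partition $(U,T,W)$ of $V$ given by
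\[
U=\{y\mid P_{AA}(x,y)>\theta p_A(x)\},\qquad W=\{y\mid P_{AA}(x,y)+P_{AS}(x,y)\le\theta p_A(x)\}.
\]
By Lemma~\ref{lem:basic}(3), it is a separation. It is $x$-definable and satisfies $x\in U$. For uniformly random $\theta$, we have
\begin{equation}\label{eq:level}
\Pr[y\in U]=\frac{P_{AA}(x,y)}{p_A(x)},\quad\Pr[y\in T]=\frac{P_{AS}(x,y)}{p_A(x)},\quad\Pr[y\in W]=\frac{P_{AB}(x,y)}{p_A(x)}.
\end{equation}
In particular, $\Ex[\omega(T)]=\kappa$ by Lemma~\ref{lem:basic}(2).

All thresholds sufficiently close to $1$ give the same level, which we call the \emph{top $A$-level}. Its outer parts are $\{y\mid P_{AA}(x,y)=p_A(x)\}$ and $\{y\mid P_{AB}(x,y)>0\}$. The latter is non-empty by Lemma~\ref{lem:basic}(2), so the top level is proper. If $x\in A$, then the first part is contained in $A$, because $y\notin A$ implies $P_{AS}(x,y)+P_{AB}(x,y)>0$.

The \emph{$B$-levels} are defined by exchanging $A$ and $B$. We call $x$ \emph{mixed} if its color occurs both in $A$ and in $B$. For mixed $x$, let $(U_x,T_x,W_x)$ be the meet of the top $A$-level and the top $B$-level at $x$. Thus $W_x$ consists of all $y$ such that $\chi(x,y)$ occurs on $A\times B$ or on $B\times A$.

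\begin{theorem}\label{thm:key}
For every mixed vertex $x$, the $x$-definable separation $(U_x,T_x,W_x)$ is a minimum separation.
\end{theorem}

\begin{proof}
Let $x$ be mixed. Choose an $A$-level $(U,T,W)$ and a $B$-level $(U',T',W')$ at $x$ with independent uniform thresholds. Let $T^*$ be the middle part of their meet, and put $D(x)=\Ex[\omega(T^*)]-\kappa$.

We first bound $D(x)$ from below. If $W\neq\emptyset$, then the meet is proper because $x\in U\cap U'$, and so $\omega(T^*)\ge\kappa$. If $W=\emptyset$, then $T^*\supseteq T'$. By independence, this event contributes at least $\Pr[W=\emptyset]\cdot\Ex[\omega(T')-\kappa]=0$ to $D(x)$. Let $q>0$ be the probability that both levels are the top levels, in which case $W\ne\emptyset$. We obtain
\begin{equation}\label{eq:lower}
D(x)\ \ge\ q\,\bigl(\omega(T_x)-\kappa\bigr)\ \ge\ 0.
\end{equation}

Next, we compute $D(x)$. We have $\omega(T^*)-\omega(T)=\omega(U\cap T')-\omega(T\cap W')$. Hence \eqref{eq:level} and independence give
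\[
p_A(x)\,p_B(x)\,D(x)=\sum_y\omega(y)\bigl(P_{AA}P_{BS}-P_{AS}P_{BA}\bigr),
\]
where all $P_{XY}$ are evaluated at $(x,y)$. If $x$ is not mixed, then the right-hand side is zero. By Lemma~\ref{lem:basic}(1), we may substitute $P_{BS}=p_S(y)-P_{AS}-P_{SS}$ and $P_{BA}=p_A(y)-P_{AA}-P_{SA}$. This yields
\[
P_{AA}P_{BS}-P_{AS}P_{BA}=\bigl(P_{AA}\,p_S(y)-P_{AS}\,p_A(y)\bigr)+\bigl(P_{AS}P_{SA}-P_{AA}P_{SS}\bigr).
\]
Multiply by $\omega(x)$ and sum over $x\in V$. By Lemma~\ref{lem:basic}(2), both terms in the first bracket sum to $\omega(A)p_A(y)p_S(y)$, so they cancel. Therefore
\[
\sum_{x\text{ mixed}}\omega(x)\,p_A(x)\,p_B(x)\,D(x)=\sum_{x,y}\omega(x)\omega(y)\bigl(P_{AS}P_{SA}-P_{AA}P_{SS}\bigr)\le0
\]
by Lemma~\ref{lem:psd}. Together with \eqref{eq:lower}, this shows that $D(x)=0$ and $\omega(T_x)=\kappa$ for every mixed $x$.
\end{proof}

\begin{corollary}\label{cor:atom}
Suppose that $\omega\equiv1$ and that $A$ is an atom. Then $U_x=A$ for every mixed $x\in A$.
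\end{corollary}

\begin{proof}
We have $U_x\subseteq A$, and $|U_x|\ge|A|$ by Theorem~\ref{thm:key}.
\end{proof}

\section{One Color}

In this section, all weights are $1$. We first consider graphs with a single edge color, and then graphs with a single vertex color.

\begin{theorem}\label{thm:edge}
Let $G$ be a connected graph with a coherent coloring $\chi$. Suppose there is a color $c$ such that $c\in\{\chi(x,y),\chi(y,x)\}$ for every edge $xy$. Then $\kappa(G)=\delta(G)$.
\end{theorem}

\begin{proof}
Suppose that $\kappa(G)<\delta(G)$. Then $G$ is not complete, and there is a minimum separation $(A,S,B)$ in which $A$ is an atom. Since $|S|<\delta(G)$, each of $A$ and $B$ contains an edge. All edges have the same two colors at their ends, and every vertex lies on an edge. So every vertex is mixed.

Let $xy$ be an edge inside $A$. By Corollary~\ref{cor:atom}, we have $y\in U_x$ and $x\in U_y$, and hence $P_{AS}(x,y)=P_{AS}(y,x)=0$. Every ordered pair of adjacent vertices has color $\chi(x,y)$ or $\chi(y,x)$. So no edge joins $A$ to $S$, contradicting the connectedness of $G$.
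\end{proof}

Every constituent graph is regular and satisfies the assumption on $\chi$. This proves Brouwer's conjecture.

\begin{corollary}\label{cor:brouwer}
The vertex connectivity of a connected constituent graph of an association scheme equals its degree.
\end{corollary}

The minimum separators of such a graph need not be neighborhoods of vertices, as cycles show.

\begin{theorem}\label{thm:vertex}
Let $G$ be a connected non-complete graph with a coherent coloring in which all vertices have the same color, and let $d$ be its degree. Then $\kappa(G)\ge\frac23(d+1)$.
\end{theorem}

\begin{proof}
Let $(A,S,B)$ be a minimum separation in which $A$ is an atom, and pick $x\in A$ and $s\in S$. All vertices are mixed. The sets $U_x$ and $U_s$ are defined by the same colors, so $|U_s|=|U_x|=|A|$ by Corollary~\ref{cor:atom}. By Theorem~\ref{thm:key}, the set $U_s$ is an atom, and it contains $s$. Lemma~\ref{lem:mader} gives $|A|\le\kappa(G)/2$. Hence $d+1\le|A|+|S|\le\frac32\kappa(G)$.
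\end{proof}

The bound is attained by the usual vertex-transitive examples. Replace each vertex of a cycle of length at least $4$ with a clique of size $m$, and join consecutive cliques completely. Then $d=3m-1$ and $\kappa=2m$. For $\kappa(G)\le2$, the theorem says that $G$ is a cycle, which is the main result of \cite[Section~3]{KN22}.

\section{Detecting Minimum Separators}

For arbitrary graphs, it remains to treat separations without mixed vertices. In the setting of Section~\ref{sec:average}, let $Z_A$ be the set of vertices whose color does not occur in $A$, and define $Z_B$ in the same way.

\begin{lemma}\label{lem:unmixed}
If $\omega(Z_A)\ge\kappa$, then for every $x\in A$, the top $A$-level at $x$ is a minimum separation.
\end{lemma}

\begin{proof}
Let $(U,T,W)$ be an $A$-level at $x$. For $y\in Z_A$, we have $P_{AA}(x,y)=0$ and so $y\notin U$. Thus $W=\emptyset$ implies $Z_A\subseteq T$. It follows that every level, proper or not, satisfies $\omega(T)\ge\kappa$. Since $\Ex[\omega(T)]=\kappa$ and the top level has positive probability, equality holds for the top level.
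\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a non-complete graph on $n$ vertices with $k:=\kappa(G)\le n/2$, and suppose that $G\simeq_2H$.
\begin{enumerate}
\item We have $\kappa(H)=k$.
\item If $v$ lies in a separator of $G$ of size $k$ and $\chi_G(v,v)=\chi_H(v',v')$, then $v'$ lies in a separator of $H$ of size $k$.
\item Suppose that $F_u=F_v$ or $\max\{|F_u|,|F_v|\}\ge k$. If a separator of $G$ of size $k$ separates $u$ from $v$ and $\chi_G(u,v)=\chi_H(u',v')$, then a separator of $H$ of size $k$ separates $u'$ from $v'$.
\end{enumerate}
\end{theorem}

\begin{proof}
For Part~1, let $\omega\equiv1$ and take a minimum separation $(A,S,B)$ of $G$. If there is no mixed vertex, then $Z_A\cup Z_B=V(G)$, so one of these sets has at least $n/2\ge k$ elements. Thus Theorem~\ref{thm:key} or Lemma~\ref{lem:unmixed} applies, possibly after exchanging $A$ and $B$. We obtain a minimum separation that is $x$-definable for some $x$. Lemma~\ref{lem:transfer} now gives $\kappa(H)\le k\le n/2$. The same argument with $G$ and $H$ exchanged gives equality.

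For Part~2, let $\omega$ be $1-\frac1{2n}$ on $F_v$ and $1$ elsewhere. The separator of every minimum separation for these weights has size $k$ and intersects $F_v$. Take such a separation $(A,S,B)$. If there is no mixed vertex, then again $Z_A\cup Z_B=V(G)$. Either one of the two sets has more than $k$ elements, or they are disjoint sets of size $k$ and one of them avoids $F_v$. In both cases, one of them has weight at least $k>\omega(S)$. As before, we find an $x$-definable minimum separation $(U,T,W)$. Pick $y\in T\cap F_v$. Since $y$ and $v'$ have the same color, there is an $x'$ with $\chi_H(x',v')=\chi_G(x,y)$. Lemma~\ref{lem:transfer} yields a separator of $H$ of size $k$ that contains $v'$.

For Part~3, let $\omega\equiv1$ and take a minimum separation with $u\in A$ and $v\in B$. If $u$ is mixed, then $v\in W_u$, and we apply Theorem~\ref{thm:key} and Lemma~\ref{lem:transfer} with $x=u$ and $x'=u'$. The case that $v$ is mixed is symmetric. Otherwise $F_u\ne F_v$, and we may assume that $|F_v|\ge k$. Since $F_v\subseteq Z_A$, the top $A$-level at $u$ is a minimum separation by Lemma~\ref{lem:unmixed}. It separates $u$ from $v$ because $P_{AB}(u,v)>0$. Again, Lemma~\ref{lem:transfer} completes the proof.
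\end{proof}

The assumption $k\le n/2$ is used only when there is no mixed vertex. So the theorem holds without it if all vertices of $G$ have the same color.

For $k=2$, the algorithm also recognizes the separators themselves. We derive this from our results as well.

\begin{theorem}[Kiefer and Neuen \cite{KN22}]\label{thm:pairs}
Let $G$ be $2$-connected and suppose that $G\simeq_2H$. If $\{u,v\}$ is a separator of $G$ and $\chi_G(u,v)=\chi_H(u',v')$, then $\{u',v'\}$ is a separator of $H$.
\end{theorem}

\begin{proof}
Let $Z$ be a union of vertex color classes. The \emph{torso} $G_Z$ is the graph on $Z$ in which two vertices are adjacent if $G$ has a path between them without inner vertices in $Z$. By (C2) and induction on the length, the color of any pair determines whether such a path exists. So the colorings restrict to jointly coherent colorings of $G_Z$ and the corresponding torso of $H$. Every separator of a torso is a separator of the whole graph.

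We are done if $\{u,v\}$ is the separator of an $x$-definable separation. Indeed, by (C2) there is an $x'$ such that $(x',u')$ and $(x',v')$ have the colors of $(x,u)$ and $(x,v)$, and Lemma~\ref{lem:transfer} applies. Put $Z=F_u\cup F_v$. If a component of $G-\{u,v\}$ avoids $Z$, then any vertex $x$ in it defines such a separation. Otherwise $\{u,v\}$ is a separator of $G_Z$. Passing to the torsos, we may thus assume that $V(G)=F_u\cup F_v$. We may also assume that no component of $G-\{u,v\}$ is a single vertex $x$, because the neighborhood of $x$ is $x$-definable. We claim that $G$ is a cycle. Then $H$ is a cycle in which $u'$ and $v'$ are distinct and non-adjacent, and the theorem follows.

Let $(A,S,B)$ be a minimum separation in which $A$ is an atom, and suppose that $|A|\ge2$. Either $A$ contains a mixed vertex, or $|Z_A|\ge|B|\ge2$. By Corollary~\ref{cor:atom} or Lemma~\ref{lem:unmixed}, the set $A$ is the first part of an $x$-definable minimum separation for some $x\in A$. By Lemma~\ref{lem:transfer}, one of $u$ and $v$ lies in an atom, contradicting Lemma~\ref{lem:mader}. So $|A|=1$, and by symmetry we may assume that the vertices in $F_u$ have degree $2$.

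Suppose that $G$ is not a cycle. Then the vertices in $F_v$ have degree at least $3$, and the regular graph $G[F_u]$ has degree at most $1$. Call a path a \emph{link} if its ends lie in $F_v$ and its inner vertices lie in $F_u$. Links have length at most $3$, and every edge lies on exactly one link. The graph $G-\{u,v\}$ has two components $C_1$ and $C_2$, each containing one neighbor of $u$. Neither is a single vertex, so the link through $u$ has ends $a_1\in C_1$ and $a_2\in C_2$. It is the only link between $C_1$ and $C_2$. Hence, in the torso on $F_v$, either $a_1$ has no neighbors besides $a_2$ and $v$, or $\{a_1,v\}$ is a separator. In both cases, $a_1$ has degree at most $2$ in this torso, where the second case uses Theorem~\ref{thm:vertex}.

Finally, the link through $u$ is the only link between its ends. By coherence, the same holds for the link through any vertex of $F_u$. So no two links have the same ends, and $a_1$ has degree at most $2$ in $G$. This is a contradiction.
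\end{proof}

\begin{remark}
The proof in \cite{KN22} uses the assertion that a $2$-connected graph is a cycle whenever each vertex has the color of a vertex in some fixed $2$-separator (Theorem~4.1 of the arXiv version). This assertion needs an exception. To see this, replace each edge of $K_4$ with a path of length $3$, and take the first and third vertex of one of these paths. The proof above covers such graphs.
\end{remark}

\section{A New Lower Bound for Graphs of Treewidth $k$}

In the construction of Cai, F\"urer, and Immerman, a parity bit travels along two vertices, and one pebble blocks it. This accounts for the factor $\frac12$ in the bound of \cite{KN22}. We encode the bit as the sign of a permutation of four vertices, so that three pebbles are needed to block it.

\begin{theorem}\label{thm:tw}
For every $r\ge4$, there are non-isomorphic graphs $G_r$ and $H_r$ of treewidth at most $4r+9$ with $G_r\simeq_{3r-1}H_r$. Consequently, for $k\ge25$,
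\[
\dimWL(\mathcal T_k)\ge3\Bigl\lfloor\frac{k-9}4\Bigr\rfloor\ge\frac{3k}4-9.
\]
\end{theorem}

\subsection{The Gadget}

We need a gadget that forces two permutations to have the same sign, while no two of its vertices fix that sign. Let $\tau(z)=z^2$ be the non-trivial automorphism of $\F_4$. Every permutation $g$ of $\F_4$ has the form $z\mapsto\alpha\sigma(z)+\mu$ with $\alpha\ne0$ and $\sigma\in\{\mathrm{id},\tau\}$. It is odd if and only if $\sigma=\tau$. We write $\prt(g)\in\F_2$ for its parity.

Let $\Pi$ be the bipartite graph with \emph{points} $(z,p)\in\F_4^2$ and \emph{lines} $[w,q]\in\F_4^2$ in which $(z,p)$ and $[w,q]$ are adjacent if $p+q=zw$. An automorphism of $\Pi$ has \emph{type} $(g,h)$ if it maps each point $(z,p)$ to a point with first coordinate $g(z)$, and each line $[w,q]$ to a line with first coordinate $h(w)$.

\begin{lemma}\label{lem:plane}
\leavevmode
\begin{enumerate}
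\item There is an automorphism of type $(g,h)$ if and only if $\prt(g)=\prt(h)$.
\item In this case, the automorphism can be chosen to fix any one given point $(z,p)$ with $g(z)=z$, or any one given line $[w,q]$ with $h(w)=w$.
\item Any two vertices of $\Pi$ are fixed by an automorphism of some type $(g,h)$ with $g$ and $h$ odd.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(z)=\alpha\sigma(z)+\mu$ and $h(w)=\beta\sigma(w)+\nu$. For $\varepsilon\in\F_4$, consider the map
\begin{equation}\label{eq:aut}
\begin{aligned}
(z,p)&\mapsto\bigl(g(z),\ \alpha\beta\sigma(p)+\alpha\nu\sigma(z)+\varepsilon\bigr),\\
[w,q]&\mapsto\bigl[h(w),\ \alpha\beta\sigma(q)+\beta\mu\sigma(w)+\mu\nu+\varepsilon\bigr].
\end{aligned}
\end{equation}
It transforms $p+q+zw$ into $\alpha\beta\sigma(p+q+zw)$, so it is an automorphism. A suitable choice of $\varepsilon$ gives Part~2.

If some type with different parities occurred, then composing with a map \eqref{eq:aut} would give an automorphism of type $(\mathrm{id},\tau)$. Write it as $(z,p)\mapsto(z,\pi_z(p))$ and $[w,q]\mapsto[w^2,\rho_w(q)]$. Then $\pi_z(p)+\rho_w(p+zw)=zw^2$ for all $z,w,p$. Setting $z=0$ and then $w=0$ shows that all $\pi_z$ and $\rho_w$ are equal. So $zw^2$ depends only on $zw$. This fails for $(z,w)=(\zeta,1)$ and $(1,\zeta)$ with $\zeta\notin\F_2$, which proves Part~1.

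For Part~3, we move the two vertices to vertices with coordinates in $\F_2$. Since the roles of points and lines are symmetric, we may assume that the first vertex is a point. Using $\mu$ and $\varepsilon$, we move it to $(0,0)$. The maps \eqref{eq:aut} with $\sigma=\mathrm{id}$, $\beta=1$, and $\mu=\varepsilon=0$ fix this point and act as
\[
(z,p)\mapsto\bigl(\alpha z,\alpha(p+\nu z)\bigr),\qquad[w,q]\mapsto[w+\nu,\alpha q].
\]
They can move any second vertex to one of $(0,0)$, $(0,1)$, $(1,0)$, $[0,0]$, and $[0,1]$. Applying $\tau$ to all coordinates is an automorphism of type $(\tau,\tau)$ that fixes these vertices. A conjugate of it has the required properties.
\end{proof}

\subsection{The Construction}

Let $m=3r+1$. We define a vertex-colored graph $X$ with the following parts, where $1\le i\le r$ and $1\le j\le m$.
\begin{itemize}
\item There are \emph{wires} $W_{i,0},\dots,W_{i,m}$, each of which is a copy of $\F_4$.
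\item For $t\in\F_2$, there are a vertex $s_{ij}^t$ and a copy $\Pi_{ij}^t$ of $\Pi$. Its point $(z,p)$ is adjacent to $s_{ij}^t$ and to $z\in W_{i,j-1}$. Its line $[w,q]$ is adjacent to $\tau^t(w)\in W_{i,j}$.
\item For $u\in\F_2$, there are vertices $b_{0j}^u,\dots,b_{rj}^u$. For $u,t\in\F_2$, there is a vertex $a_{ij}^{u,t}$ adjacent to $b_{i-1,j}^u$, $s_{ij}^t$, and $b_{ij}^{u+t}$.
\end{itemize}
Each $b_{0j}^u$ and each vertex of $W_{i,0}\cup W_{i,m}$ has its own color. Every other wire is a color class. For each $(i,j)$, there are five further classes: the vertices $s_{ij}^t$, the vertices $b_{ij}^u$, the vertices $a_{ij}^{u,t}$, the $32$ points, and the $32$ lines.

\emph{Row $i$} consists of all wires and copies of $\Pi$ with first index $i$. \emph{Column $j$} consists of all vertices outside the wires with second index $j$.

An automorphism $\psi$ of $X$ induces permutations $g_{ij}$ of the wires. It also induces bits $e_{ij}$ and $f_{ij}$, which record whether it swaps the two vertices $s_{ij}^t$ and the two vertices $b_{ij}^u$, respectively. It maps $\Pi_{ij}^t$ to $\Pi_{ij}^{t+e_{ij}}$ by a map of type $(g_{i,j-1},\,\tau^{t+e_{ij}}g_{ij}\tau^t)$. By Lemma~\ref{lem:plane}(1), such data come from an automorphism if and only if
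\begin{equation}\label{eq:parity}
g_{i,0}=g_{i,m}=\mathrm{id},\qquad f_{0j}=0,\qquad e_{ij}=\prt(g_{i,j-1})+\prt(g_{ij})=f_{i-1,j}+f_{ij}
\end{equation}
for all $i,j$. The maps on the individual copies of $\Pi$ can then be chosen independently.

Put $f(\psi)=(f_{r1},\dots,f_{rm})\in\F_2^m$. This vector is additive under composition. By \eqref{eq:parity}, we have $f_{rj}=\sum_ie_{ij}$ and $\sum_je_{ij}=0$, so $f(\psi)$ has even weight. We denote the $j$-th unit vector by $\mathbf 1_j$.

\begin{lemma}\label{lem:move}
Let $P$ be a set of at most $3r-1$ vertices, and let $j<j'$ be columns that are disjoint from $P$. Then some automorphism $\psi$ of $X$ fixes $P$ pointwise and satisfies $f(\psi)=\mathbf 1_j+\mathbf 1_{j'}$.
\end{lemma}

\begin{proof}
Some row $i$ contains at most two vertices of $P$. We use odd permutations on $W_{i,j},\dots,W_{i,j'-1}$ and the identity on all other wires. Then \eqref{eq:parity} determines all bits. They vanish outside columns $j$ and $j'$, and they give the required value of $f$. We use the identity on each copy of $\Pi$ whose two wires are fixed pointwise. It remains to fix the at most two vertices of $P$ that lie on the odd wires or in some $\Pi_{i\ell}^t$ with $j<\ell<j'$.

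If there are two of them in the same copy of $\Pi$, we choose the map on this copy and the permutations of its two wires by Lemma~\ref{lem:plane}(3). Otherwise, assign to each of them a wire vertex, namely itself or its unique neighbor on a wire. On each odd wire, choose a transposition that fixes the at most two assigned vertices. Now apply Lemma~\ref{lem:plane}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Let $G_r$ be $X$ with an additional mark on $b_{rj}^0$ for every $j$. Define $H_r$ in the same way, except that $b_{r1}^1$ is marked instead of $b_{r1}^0$. An isomorphism from $G_r$ to $H_r$ would be an automorphism of $X$ with $f(\psi)=\mathbf 1_1$, which has odd weight. So the graphs are not isomorphic.

In $\BP_{3r}(G_r,H_r)$, Duplicator maintains an automorphism $\psi$ of $X$ and a column $j$ with the following properties: $\psi$ maps each pebbled vertex of $G_r$ to its partner, column $j$ contains no pebbled vertex, and $f(\psi)=\mathbf 1_1+\mathbf 1_j$. Such a $\psi$ respects the marks outside column $j$, so the position is a partial isomorphism. Initially, $\psi=\mathrm{id}$ and $j=1$.

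Suppose that Spoiler requests a new pair. Then the set $P$ of pebbled vertices of $G_r$ has at most $3r-1$ elements. Each color class $K$ of $X$ meets at most one column, so there is a column $j_K$ disjoint from $P\cup K$. By Lemma~\ref{lem:move}, there is an automorphism $\psi_K$ that agrees with $\psi$ on $P$ and satisfies $f(\psi_K)=\mathbf 1_1+\mathbf 1_{j_K}$. (If $j_K=j$, take $\psi_K=\psi$.) Duplicator plays the bijection that agrees with $\psi_K$ on each class $K$. If Spoiler chooses a vertex in $K$, she continues with $\psi_K$ and $j_K$. Hence $G_r\simeq_{3r-1}H_r$.

To bound the treewidth, arrange the pairs $(j,i)$ on a path in lexicographic order, with bags
\[
\bigcup_{i'\le i}W_{i',j}\ \cup\ \bigcup_{i'\ge i}W_{i',j-1}\ \cup\ \{s_{ij}^t,\,b_{i-1,j}^t,\,b_{ij}^t\mid t\in\F_2\}
\]
of size $4r+10$. For each $a_{ij}^{u,t}$, attach to this bag a bag containing the vertex and its three neighbors. For each $t$, attach a bag of size $25$ containing $W_{i,j-1}$, $W_{i,j}$, $s_{ij}^t$, and the points of $\Pi_{ij}^t$. To the latter, attach for each line of $\Pi_{ij}^t$ a bag containing the line and its five neighbors. This is a tree decomposition of width $\max\{4r+9,24\}=4r+9$.

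Finally, the colors can be removed. Number the colors, including the marks, by positive integers, and attach $c$ leaves to each vertex of color $c$. This does not change the treewidth. Since $X$ has minimum degree $2$, the graphs remain non-isomorphic. Duplicator's bijections preserve colors and marks, so they extend to the leaves, and she treats a pebble on a leaf as a pebble on its neighbor.
\end{proof}

\section{Conclusion}

We have shown that $2$-WL determines the vertex connectivity whenever it is at most half the order of the graph, and we have proved Brouwer's conjecture. Two questions on separators remain open. First, we do not know whether the assumption $\kappa(G)\le n/2$ can be removed from Theorem~\ref{thm:main}. The missing case is that of a minimum separation whose two sides have no color in common and for which both $Z_A$ and $Z_B$ are smaller than the separator. Second, we do not know whether the color of a pair determines if it lies in a common minimum separator. Theorem~\ref{thm:pairs} shows this for connectivity $2$.

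For treewidth, the bounds are now $3k/4-O(1)\le\dimWL(\mathcal T_k)\le k$, and we have not closed this gap. A natural next step is to look for an analogue of Lemma~\ref{lem:plane} with five vertices per wire in which three pebbles cannot fix the sign.

\end{document}
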